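\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\img}{\mathbf{i}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\ai}{\mathsf{a}}
\newcommand{\Poi}{\mathsf{P}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\br}{\bar{\rho}}
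\newcommand{\tw}{\widetilde{\omega}}

\title{Current large deviations on a ring in the traveling-wave regimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We solve the long-time variational problem for the time-averaged current of the Weakly Asymmetric Simple Exclusion Process (WASEP) and of the Kipnis--Marchioro--Presutti (KMP) model on a ring.
For all values of the parameters, we prove that a traveling wave is optimal among all time-dependent paths, as Bodineau and Derrida predicted in 2005.
This determines the rate function and the location of the dynamical phase transition.
The proof uses a ground-state transformation, resembling in reverse the one used in \cite{tsai23} for the high moments of the Stochastic Heat Equation (SHE), and leads to an extremal problem for Lyapunov exponents that we solve by potential theory.
\end{abstract}
\maketitle

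\section{Introduction}

This paper concerns the large deviations of the current in diffusive lattice gases on the ring $\T=\R/\Z$.
In the macroscopic fluctuation theory \cite{mft15}, a system of $N$ sites follows a density $\rho$ and a current $j$, with $\rho_t+j_x=0$, with probability about $\exp(-N\iint\ell\,\d t\,\d x)$, where
\begin{align}\label{e.ell}
	\ell:=\frac{(j+\rho_x-E\sigma(\rho))^2}{4\sigma(\rho)}.
\end{align}
Here $\sigma$ is the mobility, $E$ is the external field, and the subscripts $t,x$ denote derivatives.
The rate function $\Phi(q)$ of the time-averaged current is the least cost per unit time of a long path with mean current $q$ \cite{bdgjl05,bdgjl06}.
For the Weakly Asymmetric Simple Exclusion Process (WASEP), this description is a theorem \cite{kov89,bgl23}.

The obvious candidate for the optimal path is the constant one, but it is not always optimal.
Bertini, De Sole, Gabrielli, Jona-Lasinio, and Landim \cite{bdgjl05,bdgjl06} found that traveling waves do better for large currents in the Kipnis--Marchioro--Presutti (KMP) model \cite{kmp82}.
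Bodineau and Derrida \cite{bd05} located the linear instability of the constant path.
They proposed that the optimal path beyond this point is a traveling wave, and derived the rate function from that hypothesis.
Any traveling wave gives an upper bound on $\Phi$.
The difficulty is the lower bound, since the problem is not convex and allows arbitrary time dependence.
To our knowledge, no matching lower bound has been available in the traveling-wave regimes, apart from the point $q=0$ of the WASEP, where one can simply drop the term $j^2/(4\sigma)$.

Our goal is to prove the prediction for both models.
Theorem~\ref{t.main} states that traveling waves are optimal for every density, field, and current, and that the transition occurs exactly at the linear instability.
Theorem~\ref{t.wasep} gives a formula for the generating function of the WASEP and excludes first-order transitions.

Our method has a parallel in Tsai's approach \cite{tsai23} to the high moments of the Stochastic Heat Equation (SHE).
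There, conjugation by a ground state replaces a potential with a drift.
The outcome is a system of attractive particles that runs backward in time.
The quadratic variation associated with its drift produces the Lyapunov exponent, and its optimal deviations are made of traveling clusters.
Our problem is of the same kind.
Weighting the WASEP by $\exp(-Em\times\text{integrated current})$ amounts to taking the moment of order $mN$ of G\"artner's discrete SHE \cite{gartner88}, and the field $\omega$ in Section~\ref{s.wasep} plays the role of the density of the backward particles.
On a ring, however, we have no explicit ground state, and diffusion is not negligible at our scale.
We use a ground-state transformation in the opposite direction, from a drift to a potential.
The cost of a path then becomes a functional of the Lyapunov exponents of a heat equation with a periodic potential $W(t,x)$.

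What we gain is that this functional is \emph{linear}.
Theorem~\ref{t.rep} shows that the Lyapunov exponents of every $W$ obey two families of linear inequalities.
The resulting linear program is solved by the Lam\'e potentials, which correspond to traveling waves.

We close with some related work.
The traveling waves were observed numerically in \cite{bd05,hg11,egh13} and analyzed further in \cite{zm16}.
The transition was also studied through finite-size corrections and the Bethe ansatz \cite{adlw08,pm09,simon11}.
For the totally asymmetric counterparts, see \cite{cgp17,qt21}.
Theorem~\ref{t.rep} is an expression of the fact that the spectral curve of a real heat operator is an M-curve \cite{krichever89,fkt03}.
Related structures are the slit domains of Hill's operator \cite{mo75} and the Harnack curves of dimer models \cite{kos06}.
We give a direct proof of the form we need.
For the WASEP, we use a map from the optimality equations to the imaginary-time nonlinear Schr\"odinger system, in the spirit of \cite{bsm22,mms22,kld25}.
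The computation in Section~\ref{s.trace} is modeled on the variation formula for Chern--Simons invariants \cite{kk90}.

\subsection*{Outline}
Section~\ref{s.results} states the results, and Section~\ref{s.tools} collects the tools.
Sections~\ref{s.rep}--\ref{s.ext} treat the Lyapunov exponents.
Sections~\ref{s.kmp} and \ref{s.wasep} treat the KMP model and the WASEP, respectively.

\section{Results and discussions}\label{s.results}

\subsection{The variational problem}
The two models are
\begin{align*}
	&\text{WASEP:} && \sigma(\rho)=\rho(1-\rho), && \rho\in(0,1), && E>0,\\
	&\text{KMP:} && \sigma(\rho)=\rho^2, && \rho\in(0,\infty), && E=0.
\end{align*}
Fix $\br$ in the indicated interval.
A \textbf{path} is a smooth pair $(\rho,j)$ with $\rho$ taking values in that interval, $\rho_t+j_x=0$, and $\int_\T\rho\,\d x=\br$.
Set
\begin{align}\label{e.PhiT}
	\Phi_T(q):=\inf\Big\{\frac1T\int_0^T\!\!\int_\T\ell\,\d x\,\d t\ :\ \rho(0,\cdot)=\br,\ \frac1T\int_0^T\!\!\int_\T j\,\d x\,\d t=q\Big\}.
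\end{align}
A \textbf{traveling wave} is a path that depends only on $x-ct$ for some $c\in\R$, constants included.
Let $\Phi_{\mathrm{tw}}(q)$ be the infimum of $\int_\T\ell\,\d x$ over the traveling waves with $\int_\T j\,\d x=q$.
The constant path has cost $\Phi_0(q):=(q-E\sigma(\br))^2/(4\sigma(\br))$.

\subsection{Result: optimality of traveling waves}

\begin{thm}\label{t.main}
For both models and every $q\in\R$,
\[
	\Phi(q):=\lim_{T\to\infty}\Phi_T(q)=\Phi_{\mathrm{tw}}(q).
\]
The strict inequality $\Phi(q)<\Phi_0(q)$ holds if and only if
\begin{align}\label{e.threshold}
	q^2<E^2\sigma(\br)^2-4\pi^2\sigma(\br)\quad\text{(WASEP)},
	\qquad
	|q|>2\pi\br\quad\text{(KMP)}.
\end{align}
In these regimes, the infimum is attained by the waves \eqref{e.wasepwave} and \eqref{e.kmpwave}, respectively.
\end{thm}

Theorem~\ref{t.main} is a statement about \eqref{e.PhiT}.
For the WASEP, it identifies the rate function of the particle system through \cite{bgl23}.
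For the KMP model, we do not address the passage from the microscopic model to \eqref{e.PhiT}.

\subsection{Result: Lyapunov exponents of periodic potentials}
Call a function $F$ on $\R^2$ \textbf{periodic} if $F(t,x+1)=F(t+T,x+cT)=F(t,x)$ for some $T>0$ and $c\in\R$.
Functions that appear together share the same $(T,c)$.
Write $\av{F}$ for the average over a period cell, and $\Var$, $\Cov$ for the associated variance and covariance.
For a smooth, real, periodic $W$, consider the \textbf{forward} and \textbf{backward equations}
\begin{align}\label{e.heat}
	\psi_t=\psi_{xx}+W\psi,\qquad -\psi^*_t=\psi^*_{xx}+W\psi^*.
\end{align}
For each $k\in\R$, the forward equation has a \textbf{ground state} $\psi_k=e^{\phi}$, a positive solution with $\nabla\phi$ periodic and $\av{\phi_x}=k$; see Lemma~\ref{l.basic}.
Its Lyapunov exponent is
\begin{align}\label{e.lyap}
	\av{\phi_t}=\av{W}+k^2+U_W(k),\qquad U_W(k):=\Var(\phi_x).
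\end{align}
Let $\calU$ be the set of all the functions $U_W$.
Denote the Poisson kernel and the Green function of the upper half plane $\HH$ by
\[
	\Poi_z(k):=\frac{\Im z}{\pi|k-z|^2},\qquad G(z,z'):=\frac1{2\pi}\log\Big|\frac{z'-\bar z}{z'-z}\Big|.
\]

\begin{thm}\label{t.rep}
For every $U\in\calU$, there is a measure $\nu\ge0$ on $\{\Im z\ge\pi\}$ such that
\[
	U=\int\Poi_z\,\nu(\d z),
	\qquad
	J(k):=\pi k^2+\int G(z,k+\img\pi)\,\nu(\d z)\ \text{ is finite and convex on }\R.
\]
\end{thm}

\subsection{Result: the generating function of the WASEP}
For a periodic path and $\lambda\in\R$, set $\calA_\lambda:=\lambda\av{j}-\av{\ell}$.
Let $\mu(\lambda)$ be the supremum of $\calA_\lambda$ over all periodic paths.
The supremum over the constant paths is $\mu_0(\lambda):=\sigma(\br)\lambda(\lambda+E)$.

For $\tau>0$, let $\wp$ and $\zeta$ be the Weierstrass functions with periods $1$ and $2\img\tau$.
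Put $\eta:=2\zeta(\frac12)$ and $\kk(\alpha):=\eta\alpha-\zeta(\alpha)$.
The map $\kk:(0,1)\to\R$ is an increasing bijection, whose inverse we denote by $\ai=\ai_\tau$.
Define the \textbf{cnoidal functions}
\begin{align}\label{e.cnoidal}
	U_\tau(k):=\wp(\ai(k))-2\eta-k^2,\qquad U_{\tau,\xi}:=U_\tau(\cdot+\xi),\quad\xi\in\R,
\end{align}
and let $\calC$ consist of these functions and the zero function.
For $m\in(0,1)$, set
\begin{align}\label{e.Fm}
	\calF_m(U):=\int_{k_2}^{k_1}U-\int_{-\infty}^{k_3}U-\int_{k_4}^\infty U,
	\qquad
	(k_1,k_2,k_3,k_4):=E\,(\br+m,\br,m,1).
\end{align}

\begin{thm}\label{t.wasep}
For the WASEP, $\mu(\lambda)=\mu_0(\lambda)$ when $\lambda\notin(-E,0)$, and
\[
	\mu(-Em)=\mu_0(-Em)+\frac1E\max_{U\in\calC}\calF_m(U),\qquad m\in(0,1).
\]
The maximizer is unique, and is nonzero exactly when $E^2\sigma(\br)\sigma(m)>\pi^2$.
The function $\mu$ is continuously differentiable, and $\Phi$ is its Legendre transform.
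\end{thm}

\section{Notation, definitions, tools}\label{s.tools}

\subsection{Periodic solutions}
If $\nabla\phi$ and $\nabla\tilde\phi$ are smooth and periodic, subtracting the affine parts and integrating by parts gives
\begin{align}\label{e.null}
	\Cov(\phi_t,\tilde\phi_x)=\Cov(\phi_x,\tilde\phi_t).
\end{align}

\begin{lem}\label{l.basic}
\begin{enumerate}[leftmargin=20pt,label=(\alph*)]
\item[]
\item\label{l.fp} For a bounded periodic $B$, the periodic weak solutions of $u_t=u_{xx}-(Bu)_x$ are the multiples of one continuous, strictly positive function.
\item\label{l.gs} The ground state $\psi_k$ exists, is unique up to a factor, and can be chosen smooth in $k$.
A forward solution $\psi$ with $\psi/\psi_k$ periodic is a multiple of $\psi_k$.
\item\label{l.bk} If $e^{\phi^*}$ is a backward solution with $\nabla\phi^*$ periodic and $\av{\phi^*_x}=-k$, then $\Var(\phi^*_x)=U_W(k)$.
\item\label{l.gal} Replacing $W$ by $W(t,x-ct)$ replaces $U_W$ by $U_W(\cdot+c/2)$.
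Adding a periodic function of $t$ to $W$ does not change $U_W$.
\end{enumerate}
\end{lem}
\begin{proof}
For \ref{l.fp}, pass to the moving frame.
The time-$T$ map is then a Markov operator whose kernel is bounded above and below \cite{aronson68}, so Doeblin's theorem applies.
The substitution $\psi\mapsto e^{-cx/2+c^2t/4}\psi(t,x-ct)$ gives the first claim in \ref{l.gal}, and the second is clear.
The same substitution reduces \ref{l.gs} to $c=0$.
In that case, apply the Krein--Rutman theorem to the time-$T$ map on functions with $f(x+1)=e^kf(x)$.
In \ref{l.bk}, the integral $\int_\T\psi_ke^{\phi^*}\d x$ is conserved, so $\av{\phi_t+\phi^*_t}=0$, which means $\av{\phi_x^2}=\av{(\phi^*_x)^2}$.
\end{proof}

\subsection{Reduction to periodic paths}

\begin{lem}\label{l.reduce}
Suppose that a traveling wave with $\av{j}=q$ attains $\mu(\lambda)$.
Then $\lim_{T\to\infty}\Phi_T(q)=\Phi_{\mathrm{tw}}(q)=\lambda q-\mu(\lambda)$.
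\end{lem}
\begin{proof}
Joining the constant profile to the wave in unit time, with $\int_\T j\,\d x=q$ throughout, gives $\limsup_T\Phi_T(q)\le\lambda q-\mu(\lambda)$.
Conversely, take a path as in \eqref{e.PhiT}.
Continue it for unit time with $j=-\rho_x$, at cost at most $E^2/16$.
The resulting profile is bounded in $C^1$ and stays away from the ends of the state interval, with bounds that depend only on $\br$.
Return to $\br$ by linear interpolation in unit time, with $\int_\T j\,\d x=0$.
Repeat the resulting loop and mollify in time.
Comparison with $\mu(\lambda)$ gives $T(\lambda q-\Phi_T(q))\le(T+2)\mu(\lambda)+C$, with $C$ independent of $T$.
Finally, traveling waves are periodic, so $\Phi_{\mathrm{tw}}(q)\ge\lambda q-\mu(\lambda)$.
\end{proof}

For the WASEP, the same proof covers non-smooth paths.
Indeed, $(j+\rho_x)^2/\sigma(\rho)$ is convex and the other terms in $\iint\ell$ are continuous, so one can mix the loop with the constant path and mollify in both variables.

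\subsection{The cnoidal functions}\label{s.cnoidal}
We use standard facts about elliptic functions \cite[Ch.~20--22]{ww27}.
By Legendre's relation,
\[
	b(x):=\kk(x+\img\tau)-\img\pi
\]
is real on $\R$, odd, and $1$-periodic.
Its derivative $b'=\wp(\cdot+\img\tau)+\eta$ is even and strictly increasing on $[0,\frac12]$.
Since $b'$ has mean zero,
\begin{align}\label{e.order}
	b'(0)<0<b'(\tfrac12)<\kk'(\tfrac12)=\min_{(0,1)}\kk'.
\end{align}
By the argument principle, $\kk$ maps the annulus $\{0<\Im\alpha<\tau\}/\Z$ conformally onto $\Omega:=\HH\setminus S$, where $S:=b(\R)+\img\pi$ is a horizontal \textbf{slit}.
Hence $\ai$ and $U_\tau$ extend to $\Omega$, and $U_\tau(z)=O(z^{-2})$ at infinity.
The function $U_\tau$ jumps across every interior point of $S$, because $b'$ has opposite signs at the two preimages.

For $\alpha\in(0,1)$, set $p(x;\alpha):=\kk(\alpha)+b(x)-b(x+\alpha)$.
The addition formula $(\zeta(u+\alpha)-\zeta(u)-\zeta(\alpha))^2=\wp(u+\alpha)+\wp(u)+\wp(\alpha)$ with $u=x+\img\tau$ gives
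\begin{align}\label{e.lame}
	p_x+p^2-2b'=\wp(\alpha)-2\eta.
\end{align}
Thus $p$ is the logarithmic derivative of a ground state of $W=-2b'$, and $U_\tau=U_W$.
In particular, $\calC\subset\calU$, and
\begin{align}\label{e.auto}
	U_\tau(\kk(\alpha))=2R_b(0)-2R_b(\alpha),\qquad R_b(\alpha):=\int_\T b(x)b(x+\alpha)\,\d x.
\end{align}

\begin{lem}\label{l.tau}
We have $\partial_\tau U_\tau=-C_\tau\ai'_\tau$ with $C_\tau>0$, and $\max\ai'_\tau\to0$ as $\tau\to0$.
As $\tau\to\infty$, there are positive $\varepsilon_\tau\to0$ such that both $\ai'_\tau$ and $U_\tau/\varepsilon_\tau$ converge to $\Poi_{\img\pi}$, in $L^1(\R)$ and in $C^1_{\mathrm{loc}}(\R)$.
\end{lem}
\begin{proof}
Write $\kk=-\vartheta'/\vartheta$, where the odd theta function $\vartheta$ solves $2\pi\partial_\tau\vartheta=\vartheta''$.
Then $2\pi\partial_\tau\kk=\kk''-2\kk\kk'$.
Differentiating $U_\tau=\kk'\circ\ai-3\eta-k^2$ at fixed $k$ gives
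\[
	2\pi\partial_\tau U_\tau
	=\kk'''-2(\kk')^2-\frac{(\kk'')^2}{\kk'}+\mathrm{const}
	=\frac{4b'(0)b'(\frac12)\kk'(\frac12)}{\kk'}+\mathrm{const}.
\]
The second equality uses the equation of $\wp$, which reads $(\kk'')^2=4(\kk'-b'(0))(\kk'-b'(\frac12))(\kk'-\kk'(\frac12))$.
Sending $k\to\infty$ shows that the last constant is zero, and \eqref{e.order} gives the sign.

The limits of $\ai'_\tau$ follow from $\kk'(\alpha)=\sum_{n\in\Z}\pi^2/\sin^2(\pi(\alpha+2\img n\tau))$ and the fact that each $\ai'_\tau$ is a probability density.
As $\tau\to\infty$ we also have $b\to0$, so $U_\tau\to0$ by \eqref{e.auto}.
Therefore
\begin{align}\label{e.Uint}
	U_\tau=\int_\tau^\infty C_{\tau'}\,\ai'_{\tau'}\,\d\tau',
\end{align}
and we take $\varepsilon_\tau:=\int_\tau^\infty C_{\tau'}\,\d\tau'$.
\end{proof}

\section{Lyapunov exponents: the integral representation}\label{s.rep}

Here we prove Theorem~\ref{t.rep}.
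By Lemma~\ref{l.basic}\ref{l.gal}, we may assume that $c=0$ and $\int_\T W(t,x)\,\d x=0$ for all $t$.
For $z=k+\img\theta$, identify $L^2[0,1]$ with the functions on $\R$ such that $f(x+1)=e^zf(x)$.
Let $M(z)$ be the time-$T$ map of the forward equation on this space.
It is compact, entire in $z$, and $2\pi\img$-periodic, and $M(\bar z)=\overline{M(z)}$.
List the moduli of its eigenvalues, with algebraic multiplicity, as $e^{T\gamma_1(z)}\ge e^{T\gamma_2(z)}\ge\cdots$.
Each $\gamma_n$ is even and $2\pi$-periodic in $\theta$, and $\gamma_1(k)=k^2+U_W(k)$.

\medskip
\noindent\textbf{Step 1: comparison with $W=0$.}
We claim that the $\gamma_n$ are finite and continuous, and that
\begin{align}\label{e.compare}
	\big|\gamma_n(k+\img\theta)-k^2+\theta^2\big|\le\frac{C}{1+\theta\operatorname{dist}(\theta,\pi\Z)},\qquad\theta\in[(n-1)\pi,n\pi],
\end{align}
where $C$ depends only on $w:=\|W\|_\infty$.
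For $W=0$, the exponents $\gamma^0_n$ are the numbers $k^2-(\theta+2\pi l)^2$, $l\in\Z$, in decreasing order.
In particular, $\gamma^0_n=k^2-\theta^2$ for $\theta$ as in \eqref{e.compare}.

An eigenvalue $e^{T\Lambda}$ of $M(z)$ gives a periodic $F\ne0$ with $(\partial_t+\Lambda-(\partial_x+z)^2)F=WF$.
The spatial Fourier modes of $F$ satisfy
\begin{align}\label{e.modes}
	\big|\Re\Lambda-k^2+(\theta+2\pi l)^2\big|\,\|F_l\|_2\le\|(WF)_l\|_2.
\end{align}
Hence $\Re\Lambda\in\bigcup_n[\gamma^0_n-w,\gamma^0_n+w]$.
The components of this set have bounded length, since $\gamma^0_n-\gamma^0_{n+2}\ge4\pi^2n$.
Along the homotopy $uW$, $u\in[0,1]$, the number of eigenvalues attached to each component is constant.
So $\gamma_n$ lies in the same component as $\gamma^0_n$, which gives finiteness, continuity, and $|\gamma_n-\gamma^0_n|\le C$.

Next, the free exponents with $l\ne0$ are at distance at least $\delta:=2\theta\operatorname{dist}(\theta,\pi\Z)$ from $k^2-\theta^2$.
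For large $\delta$, \eqref{e.modes} hence gives $\|F-F_0\|_2\le C\|F\|_2/\delta$ for the $n$th eigenvalue.
Since $W$ has zero spatial mean, $(WF)_0=(W(F-F_0))_0$.
Now \eqref{e.modes} with $l=0$ gives \eqref{e.compare}.

\medskip
\noindent\textbf{Step 2: a determinant that does not vanish.}
Fix $n,p\ge1$ and two families of disjoint intervals $I_1<\cdots<I_n$ and $I'_1<\cdots<I'_n$ in $(0,1)$.
We claim that
\begin{align}\label{e.det}
	d_p(z):=\det\Big[\int_{I'_a}M(z)^p\mathbf{1}_{I_{a'}}\,\d x\Big]_{a,a'=1}^n\ne0
	\qquad\text{unless }(-1)^ne^z\in(0,\infty).
\end{align}
Suppose that $d_p(z)=0$.
Then some $f=\sum_ac_a\mathbf{1}_{I_a}\ne0$, extended by $f(x+1)=e^zf(x)$, evolves at time $pT$ into a function $\psi$ with $\int_{I'_a}\psi=0$ for all $a$.
A nontrivial real solution of at most exponential growth has a discrete zero set at each positive time \cite[Thm.~A]{angenent88}, so $\psi\not\equiv0$ on each $I'_a$.
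Let $\varphi$ be uniform on $[0,2\pi)$.
Almost surely, $\Re(e^{\img\varphi}\psi)$ takes both signs in every $I'_a$.

The evolution of $f\mathbf{1}_{[-L,L']}$ converges to $\psi$ uniformly on $[0,1]$ as $L,L'\to\infty$.
A unit shift multiplies $f$ by $e^z$, which does not affect the law of the phase.
Hence the evolution of $\Re(e^{\img\varphi}f\mathbf{1}_{[0,L]})$ has on average at least $(n-o(1))L$ sign changes at time $pT$.

On the other hand, $\Re(e^{\img\varphi}c)$ and $\Re(e^{\img\varphi}c')$ have opposite signs with probability $|\arg(c'/c)|/\pi$.
The initial function therefore has on average at most $n'L$ sign changes, for integer $L$, where $n'\le n$.
Further, $n'<n$ unless all the $c_a$ are nonzero and the ratios $c_2/c_1,\ldots,c_n/c_{n-1},e^zc_1/c_n$ are all negative.
The number of sign changes cannot increase, because the kernel of \eqref{e.heat} on $\R$ is totally positive \cite{km59}.
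So these ratios are negative, and multiplying them proves \eqref{e.det}.

\medskip
\noindent\textbf{Step 3: $\Sigma_n:=\gamma_1+\cdots+\gamma_n$ is harmonic on the strip $|\theta-(n-1)\pi|<\pi$.}
This is an argument of Lee--Yang type.
The spectral radius of the exterior power $\wedge^nM(z)$ is $e^{T\Sigma_n(z)}$, and $d_p$ is a matrix element of $(\wedge^nM)^p$.
By \eqref{e.det}, the functions $u_p:=(pT)^{-1}\log|d_p|$ are harmonic on the strip.
They are even about its midline and locally bounded above, uniformly in $p$.

On the midline, $(-1)^{n-1}e^z>0$.
There, the kernel of $\wedge^nM(z)$ on ordered $n$-tuples is strictly positive.
Indeed, by the Karlin--McGregor formula on the circle \cite{km59,lw16}, it is the Feynman--Kac weight of $n$ non-colliding paths on $\T$, with a factor $((-1)^{n-1}e^z)^{\pm1}$ for each winding.
Jentzsch's theorem then gives $u_p\to\Sigma_n$ on the midline.

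By Harnack's principle, $(u_p)$ is precompact.
All its limit points have the same Cauchy data on the midline.
Hence $u_p$ converges on the strip to a harmonic function $u$ that does not depend on the intervals.
The vectors $\mathbf{1}_{I_1}\wedge\cdots\wedge\mathbf{1}_{I_n}$ span a dense subspace, so each pole of the resolvent of $\wedge^nM(z)$ appears in a matrix element between two of them.
Therefore $u=\Sigma_n$.

\medskip
\noindent\textbf{Step 4: completing the proof.}
For $\theta\ge0$, define
\[
	D(k+\img\theta):=\int_0^\theta\big(\gamma_{\lceil\theta'/\pi\rceil}(k+\img\theta')-k^2+\theta'^2\big)\,\d\theta'.
\]
Each $\gamma_n(k+\img\,\cdot)$ has the same integral over all the intervals $[(l-1)\pi,l\pi]$.
So, with $\Sigma_0:=0$, for $\theta\in[(n-1)\pi,n\pi]$,
\[
	D(z)+\tfrac13\Im z^3=\int_{(n-1)\pi}^\theta\Sigma_n(k+\img\theta')\,\d\theta'+\int_\theta^{n\pi}\Sigma_{n-1}(k+\img\theta')\,\d\theta'.
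\]
By Step~3 and periodicity, each integrand is harmonic across the fixed endpoint of its integral and is even about it.
Hence both integrals are harmonic, and $D$ is harmonic off the lines $\theta\in\pi\Z$.

Across $\theta=n\pi$, the derivative $\partial_\theta D$ jumps by $\gamma_{n+1}-\gamma_n\le0$.
No harmonic function can then touch $D-\varepsilon|\theta-n\pi|$ from below on that line.
Sending $\varepsilon\to0$ shows that $D$ is superharmonic on $\HH$.

By \eqref{e.compare}, $D$ is bounded on horizontal strips, and $\sup_k|D(k+\img\theta)|=o(\theta)$ as $\theta\to\infty$.
The minimum principle for $D+\varepsilon\theta$ on wide strips gives $D\ge0$.
Since $D$ vanishes continuously on $\R$ and is $o(\theta)$, the Riesz decomposition reads $D=\int G(z,\cdot)\,\nu(\d z)$, with $\nu=-\Delta D\ge0$ supported in $\{\Im z\ge\pi\}$.
Applying $\partial_\theta$ at $\theta=0$ gives $U_W=\int\Poi_z\,\nu(\d z)$.

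Finally, $J(k)=\frac{\pi^3}{3}+\frac12\int_{-\pi}^\pi\gamma_1(k+\img\theta)\,\d\theta$.
The logarithm of the spectral radius of an analytic family is subharmonic \cite{vesentini68}.
The mean of $\gamma_1$ over a period in $\theta$ is therefore convex in $k$.
\qed

\section{Lyapunov exponents: the extremal problems}\label{s.ext}

In this section, $\calF$ denotes either $\calF_m$ from \eqref{e.Fm} or
\[
	\calG_\lambda(U):=-\lambda U'(0)-U(0).
\]
Set $R:=E\sqrt{\sigma(\br)\sigma(m)}$ in the first case and $R:=|\lambda|$ in the second.

\begin{prop}\label{p.ext}
\begin{enumerate}[leftmargin=20pt,label=(\alph*)]
\item[]
\item\label{p.ext.a} There is a $k_0\in\R$ such that $\calF(\Poi_z)$ has the sign of $R-|z-k_0|$ for all $z\in\HH$.
If $R\le\pi$, then $\calF\le0$ on $\calU$, and $\calF<0$ on $\calC\setminus\{0\}$.
\item\label{p.ext.b} If $(\tau,\xi)$ is a critical point of $\calF(U_{\tau,\xi})$, then $U_{\tau,\xi}$ maximizes $\calF$ over $\calU$, and no other cnoidal function does.
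\end{enumerate}
\end{prop}

\begin{proof}[Proof of Part~\ref{p.ext.a}]
Direct calculation gives $\calG_\lambda(\Poi_z)=(\lambda^2-|z+\lambda|^2)\Im z/(\pi|z|^4)$.
For $\calF_m$, take $k_0:=E(\br+m-\br m)$, so that $(k_1-k_0)(k_4-k_0)=(k_2-k_0)(k_3-k_0)=R^2$.
With $Z:=z+k_0+R^2/(z-k_0)$,
\[
	\pi\calF_m(\Poi_z)=\arg\Big(-\frac{(z-k_1)(z-k_4)}{(z-k_2)(z-k_3)}\Big)=\arg\Big(-\frac{Z-k_1-k_4}{Z-k_2-k_3}\Big)\in(-\pi,\pi).
\]
This has the sign of $-\Im Z$, which is that of $R-|z-k_0|$.

If $R\le\pi$, Theorem~\ref{t.rep} gives $\calF\le0$ on $\calU$.
Equality forces $\nu$ to be carried by one point, so $U$ is rational.
A cnoidal function is not rational, since it jumps across its slit.
\end{proof}

\begin{proof}[Proof of Part~\ref{p.ext.b}]
Replace $\calF$ by $U\mapsto\calF(U(\cdot+\xi))$.
By Lemma~\ref{l.tau}, criticality then means
\begin{align}\label{e.crit}
	\calF(\ai')=0,\qquad\calF(U'_\tau)=0.
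\end{align}

\medskip
\noindent\textbf{Step 1: a formula for $\calF(U)-\calF(U_\tau)$.}
The Poisson kernel of the annulus for its lower boundary is $\Pi(\alpha):=\frac1\pi\Im\kk(\alpha)-\frac1\tau\Im\alpha$.
The Poisson kernel of $\Omega$ for $\R$ is hence $\Poi^\Omega_z(k):=\Pi(\ai(z)-\ai(k))\ai'(k)$, which we extend by zero to $z\in S$.
Set
\[
	H(z):=\calF(\Poi^\Omega_z),\qquad g(x):=-\partial_yH(\kk(x+\img y))\big|_{y=\tau}.
\]
Let $D$ be harmonic on $\Omega$ and zero on $\R$, with $D\circ\kk$ continuous on the closed annulus.
Differentiating the Poisson formula for $D\circ\kk$ at the lower boundary and applying $\calF$ gives
\begin{align}\label{e.green}
	\calF(\partial_\theta D|_\R)=\int_\T(D\circ\kk)(x+\img\tau)\,g(x)\,\d x.
\end{align}

We use \eqref{e.green} for $D=\Im\ai$, $\Im U_\tau$, and $\Im\int^zU_\tau$.
Since $\wp$ and $\d\kk$ are real on $\R+\img\tau$, the last function is single-valued, and the three boundary values are $\tau$, $-2\pi b$, and $\mathrm{const}-\pi b^2$.
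Together with \eqref{e.crit}, this gives
\begin{align}\label{e.moments}
	\int_\T g=0,\qquad\int_\T bg=0,\qquad\calF(U_\tau)=-\pi\int_\T b^2g.
\end{align}
Next, let $D$ be the difference between $G(z,\cdot)$ and the Green function of $\Omega$ with pole $z$.
Then \eqref{e.green} reads $\calF(\Poi_z)=H(z)+\int_\T G(z,b+\img\pi)g$, which extends to $z\in S$ by continuity.
Integrate this against the measure $\nu$ of a given $U\in\calU$ to get
\begin{align}\label{e.diff}
	\calF(U)-\calF(U_\tau)=\int H\,\d\nu+\int_\T J(b(x))\,g(x)\,\d x.
\end{align}
We will show that both terms on the right are nonpositive.

\medskip
\noindent\textbf{Step 2: the sign of $H$ on the annulus.}
We claim that there is an $\alpha_0\in(0,\frac12)$ such that $H\circ\kk$ is odd under the reflection in $\Re\alpha=\alpha_0$ and is positive for $\alpha_0<\Re\alpha<\alpha_0+\frac12$.

For $\calF_m$, set $\alpha_i:=\ai(k_i+\xi)$, and note that $\alpha_2,\alpha_3<\alpha_1,\alpha_4$.
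The first condition in \eqref{e.crit} reads
\begin{align}\label{e.abel}
	\alpha_1+\alpha_4=\alpha_2+\alpha_3+1.
\end{align}
On $(0,1)$, the boundary value of $H\circ\kk$ is $1$ between the two middle $\alpha_i$, is $-1$ outside the two extreme ones, and is $0$ elsewhere.
Take $\alpha_0:=(\alpha_2+\alpha_3)/2$.
By \eqref{e.abel}, these boundary values are odd about $\alpha_0$ and nonnegative on $(\alpha_0,\alpha_0+\frac12)$.
The claim follows from the maximum principle.

For $\calG_\lambda$, set $\alpha_*:=\ai(\xi)$.
The condition reads $\lambda\ai''(\xi)+\ai'(\xi)=0$, or $\lambda\wp'(\alpha_*)=\kk'(\alpha_*)^2$.
It gives $H(\kk(\alpha))=\frac\lambda\pi\ai'(\xi)^2\Im\wp(\alpha-\alpha_*)$.
Recall that $\Im\wp<0$ on $(0,\frac12)+\img(0,\tau)$.
If $\alpha_*<\frac12$, then $\lambda<0$ and we take $\alpha_0:=\alpha_*$.
Otherwise $\alpha_*>\frac12$ and $\lambda>0$, and we take $\alpha_0:=\alpha_*-\frac12$.

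In both cases, $g$ is odd about $\alpha_0$ and, by Hopf's lemma, positive on $(\alpha_0,\alpha_0+\frac12)$.

\medskip
\noindent\textbf{Step 3: counting zeros.}
For $x\in\R$, the function $N_x(r):=b'(x+r)+b'(x-r)$ is even, nonconstant, and elliptic of order at most four.
It is hence a rational function of $\wp(r)$ of degree at most two.
Since $\wp$ is injective on $[0,\frac12]\cup\img[0,\tau]$,
\begin{align}\label{e.two}
	N_x\text{ has at most two zeros on }[0,\tfrac12]\cup\img[0,\tau],
\end{align}
where the zeros in $(0,\frac12)$ are counted with multiplicity.

Let $f(r):=b(\alpha_0+r)-b(\alpha_0-r)$, so that $f(0)=f(\frac12)=0$ and $f'=N_{\alpha_0}$.
By \eqref{e.moments}, $\int_0^{1/2}f(r)g(\alpha_0+r)\,\d r=0$, so $f$ changes sign at some $r_0\in(0,\frac12)$.
By Rolle's theorem and \eqref{e.two}, $f'$ has two simple zeros in $(0,\frac12)$ and no others in $[0,\frac12]$.
Thus $r_0$ is the only zero of $f$ in $(0,\frac12)$.
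Also, $b'(\alpha_0)=f'(0)/2$ and $b'(\alpha_0+\frac12)=f'(\frac12)/2$ are nonzero and have the same sign.

That sign is positive.
To see this, let $B:=\kk'(\frac12)-b'>0$.
By the half-period formula for $\wp$, the product $B(x)B(x+\frac12)$ is constant.
The constant equals $\exp(2\int_\T\log B)\le\kk'(\frac12)^2$, so $b'(x)$ and $b'(x+\frac12)$ cannot both be negative.
As $b'$ is unimodal on $[0,1]$, we conclude that
\begin{align}\label{e.signs}
	b'>0\text{ on }[\alpha_0,\alpha_0+\tfrac12],\qquad f>0\text{ on }(0,r_0),\qquad f<0\text{ on }(r_0,\tfrac12).
\end{align}

\medskip
\noindent\textbf{Step 4: the first term in \eqref{e.diff}.}
Take $x\in[\alpha_0,\alpha_0+\frac12]$ and consider
\[
	\pi-\Im\kk(x+\img\tau-\img y)=\frac12\int_0^yN_x(\img y')\,\d y'.
\]
This function vanishes at $y=0$ with slope $b'(x)>0$, and equals $\pi$ at $y=\tau$.
If it were nonpositive somewhere in $(0,\tau)$, then $N_x$ would have two zeros on $\img(0,\tau)$.
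It has another zero in $(0,\frac12)$, because $\int_0^{1/2}N_x=0$.
This contradicts \eqref{e.two}.
Hence $\kk$ maps the half of the annulus where $H\circ\kk\ge0$ into $\{\Im z<\pi\}$.
In other words, $H<0$ on $\{\Im z\ge\pi\}\setminus S$.
So $\int H\,\d\nu\le0$, with equality only if $\nu$ is carried by $S$.

\medskip
\noindent\textbf{Step 5: the second term in \eqref{e.diff}.}
By \eqref{e.moments}, we may subtract a linear function from the convex function $J$ so that it is minimal at $b_0:=b(\alpha_0+r_0)$.
By \eqref{e.signs}, $b(\alpha_0+r)$ lies between $b_0$ and $b(\alpha_0-r)$ for every $r\in(0,\frac12)$.
Therefore
\[
	\int_\T J(b)g=\int_0^{1/2}\big(J(b(\alpha_0+r))-J(b(\alpha_0-r))\big)\,g(\alpha_0+r)\,\d r\le0.
\]

This proves that $U_\tau$ is a maximizer.
By Step~4, any maximizer extends holomorphically to $\HH\setminus S$, so the slit of a cnoidal maximizer is contained in $S$.
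Such a maximizer is also critical, and exchanging the roles shows that the two slits coincide.
The slit determines $\tau$ through the conformal modulus of its complement, and the shift through its center.
\end{proof}

\section{Application to the KMP model}\label{s.kmp}

Here we prove Theorem~\ref{t.main} for the KMP model.
By scaling, we take $\br=1$.

\subsection{From drifts to potentials}
Given a periodic path, let $v:=(j+\rho_x)/\rho$, so that $\rho_t=\rho_{xx}-(v\rho)_x$ and $\ell=v^2/4$.
Pass to the frame $x+X(t)$ with $X'=\int_\T v\,\d x-\av{v}$.
This replaces $v$ by $v-X'$, preserves $\av{j}$, and does not increase $\av{\ell}$.
We may hence assume that $\int_\T v\,\d x$ is constant.

Set $\phi:=-\frac12\int_0^xv$ and $W:=\phi_t-\phi_{xx}-\phi_x^2$.
Then $e^\phi$ is the ground state of $W$ with $k=-\av{v}/2$.
The function $Y:=\partial_k\log\psi_k$ solves $Y_t=Y_{xx}-vY_x$ and has $\av{Y_x}=1$.
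Lemma~\ref{l.basic}\ref{l.fp} gives $Y_x=\rho$, and so $Y_t=-j$.
By \eqref{e.lyap},
\begin{align}\label{e.kmpid}
	\av{\ell}=k^2+U_W(k),\qquad\av{j}=-2k-U'_W(k).
\end{align}
Consequently,
\begin{align}\label{e.kmpA}
	\calA_\lambda=\lambda^2-(k+\lambda)^2+\calG_\lambda(U_W(k+\cdot)),
	\qquad
	\mu(\lambda)\le\lambda^2+\sup_{\calU}\calG_\lambda.
\end{align}

Conversely, every $(W,k)$ gives a path $(\rho,j)=(Y_x,-Y_t)$ that satisfies \eqref{e.kmpid}.
Take $W=-2b'(x-ct)$ with $c=2(\xi-k)$.
Then $U_W(k+\cdot)=U_{\tau,\xi}$, and the path is the traveling wave
\begin{align}\label{e.kmpwave}
	\rho=1-\frac{b'(x-ct+\alpha)}{\kk'(\alpha)},\qquad\alpha=\ai(\xi).
\end{align}

\subsection{Proof of Theorem~\ref{t.main} for the KMP model}
If $|q|\le2\pi$, take $\lambda=q/2$.
By \eqref{e.kmpA} and Proposition~\ref{p.ext}\ref{p.ext.a}, the constant path attains $\mu(\lambda)$, and Lemma~\ref{l.reduce} applies.

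Now let $|q|>2\pi$.
For each $(\tau,\xi)$, choose $k$ so that the wave \eqref{e.kmpwave} has $\av{j}=q$.
By \eqref{e.kmpid}, its cost is
\[
	I(\tau,\xi):=\tfrac14\big(q+U'_\tau(\xi)\big)^2+U_\tau(\xi)=\tfrac14q^2-\calG_{q/2}(U_{\tau,\xi})+\tfrac14U'_\tau(\xi)^2.
\]
Lemma~\ref{l.tau} for large $\tau$ and Proposition~\ref{p.ext}\ref{p.ext.a} show that $\inf I<q^2/4$.

Let us show that the infimum is attained.
For a traveling wave, $4\av{\ell}=\av{(j^2+\rho_x^2)/\rho^2}$.
Along a minimizing sequence, $\log\rho$ is therefore bounded in $H^1(\T)$, and we may assume that the profiles converge uniformly.
The limit is not constant, because $q^2=\av{\rho v}^2\le4\av{\rho^2}\av{\ell}$.
On the other hand, \eqref{e.kmpwave} tends to $1$ if $\tau\to\infty$, or if $|\xi|\to\infty$ with $\tau$ in a compact subset of $(0,\infty)$.
If $\tau\to0$, use that the profile is a translate of $\min\rho+(\max\rho-\min\rho)\operatorname{cn}^2(2Kx)$, in Jacobi's notation, with modulus tending to $1$.
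Then $\operatorname{cn}^2(2Kx)\to0$ for $x\notin\Z$, and the limit would again be constant.
So the sequence stays in a compact set.

At a minimizer, set $\lambda:=-k=\frac12(q+U'_\tau(\xi))$.
The condition $\nabla I=0$ says that $(\tau,\xi)$ is critical for $\calG_\lambda(U_{\tau,\xi})$.
By Proposition~\ref{p.ext}\ref{p.ext.b} and \eqref{e.kmpA}, the wave attains $\mu(\lambda)$.
Lemma~\ref{l.reduce} completes the proof.
\qed

\section{Application to the WASEP}\label{s.wasep}

Fix $m\in(0,1)$ and $\lambda=-Em$.
Describe a path by the control $\omega$ defined through
\begin{align}\label{e.control}
	j=-\rho_x+E\sigma(\rho)(1-2\omega),\qquad\text{so that }\ \ell=E^2\sigma(\rho)\omega^2.
\end{align}
Unlike in Section~\ref{s.kmp}, we will attach a potential only to the solutions of the optimality equations
\begin{align}\label{e.system}
	\rho_t=\rho_{xx}-E\big(\sigma(\rho)\sigma'(\omega)\big)_x,
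	\qquad
	\omega_t=-\omega_{xx}-E\big(\sigma'(\rho)\sigma(\omega)\big)_x.
\end{align}
A \textbf{critical pair} is a smooth periodic solution $(\rho,\omega)$ of \eqref{e.system} with values in $(0,1)^2$ such that $\av{\rho}=\br$, $\av{\omega}=m$, and $\Cov(\rho,\omega)=0$.

\subsection{Reduction to critical pairs}

\begin{prop}\label{p.critical}
For every periodic path, there is a critical pair whose value of $\calA_\lambda$ is at least as large.
\end{prop}
\begin{proof}
Let $T$ be the period of the path, and let $L\ge2$ bound its control.
In a frame moving at speed $c$, we maximize
\[
	\calA_\lambda=-E^2\av{\sigma(\rho)(m(1-2\omega)+\omega^2)}
\]
over $c\in\R$, measurable $|\omega|\le L$, and weak solutions $\rho\in[0,1]$ with mean $\br$ of
\begin{align}\label{e.state}
	\rho_t=\rho_{xx}+c\rho_x-E(\sigma(\rho)(1-2\omega))_x\qquad\text{on }(\R/T\Z)\times\T.
\end{align}
Changing $c$ by $1/T$ is only a change of frame, so we may keep $c$ bounded.
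The energy estimate and the Aubin--Lions lemma make the densities precompact in $L^2$.
The controls are weak* compact, and $\calA_\lambda$ is concave in $\omega$.
Hence a maximizer exists.

Both $\rho$ and $1-\rho$ solve equations as in Lemma~\ref{l.basic}\ref{l.fp}, so $\rho$ is continuous and $0<\rho<1$.
On mean-zero functions, $(\partial_t-\partial_{xx})^{-1}\partial_x$ is compact from $L^\infty$ to $C$, and the linearization of \eqref{e.state} is injective by the same lemma.
By the implicit function theorem, $\rho$ depends smoothly on $(\omega,c)$ near the maximizer.

By the Fredholm alternative, there is a periodic $p$ such that $u:=m+p_x$ is H\"older continuous and
\begin{align}\label{e.adjoint}
	p_t-cp_x+p_{xx}+E\sigma'(\rho)\big(u(1-2\omega)+\omega^2\big)=\mathrm{const}.
\end{align}
Testing the linearization of \eqref{e.state} against $p$ gives
\[
	\delta\calA_\lambda=2E^2\av{\sigma(\rho)(u-\omega)\,\delta\omega}+E\Cov(u,\rho)\,\delta c.
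\]
So $\Cov(u,\rho)=0$, and $\omega$ is the projection of $u$ onto $[-L,L]$.
The expression $u(1-2\omega)+\omega^2$ is thus a Lipschitz function of $u$ that equals $\sigma(u)$ on $[-L,L]$, and it vanishes at $u=0,1$.
Differentiating \eqref{e.adjoint} in $x$ shows that $u$ and $1-u$ solve time-reversed equations as in Lemma~\ref{l.basic}\ref{l.fp}.
Their means are positive, so $0<u<1$ and $\omega=u$.
In the original frame, we obtain \eqref{e.system}, and Schauder estimates give smoothness.
\end{proof}

\subsection{A trace formula}\label{s.trace}

\begin{prop}\label{p.trace}
For every critical pair, there are a smooth periodic $W$ and a positive backward solution $\psi^*$ with $\psi^*_x/\psi^*=E((1-\rho)(1-\omega)-\frac12)$ such that
\[
	\calA_\lambda=\mu_0(\lambda)+\tfrac1E\calF_m\big(U_W(\cdot+k_*)\big),\qquad k_*:=-\av{\psi^*_x/\psi^*}-k_1.
\]
\end{prop}
\begin{proof}
Rescale $(t,x)\mapsto(E^2t,Ex)$.
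This sets $E=1$ and changes the length of the ring, which plays no role below.
Note that $k_*=-\frac12-\br m$.

\medskip
\noindent\textbf{Step 1: the potential.}
Let $\tw:=\omega+\rho_x/\sigma(\rho)$, so that $j=\sigma(\rho)(1-\omega-\tw)$.
Set $j^*:=\omega_x+\sigma'(\rho)\sigma(\omega)$ and $\tilde\jmath:=-\tw_x+\sigma'(\rho)\sigma(\tw)$.
From \eqref{e.system}, $\omega_t=-j^*_x$ and $\rho_t/\sigma(\rho)=j^*-\tilde\jmath$.
Hence $\tw_t=-\tilde\jmath_x$, and $\tw>0$ by Lemma~\ref{l.basic}\ref{l.fp}.
Define two triples $(\kappa,y,s)$ by
\begin{align*}
	(\kappa_+,y_+,s_+)&:=\big(\tfrac12,\ \rho\tw,\ (1-\rho)(1-\omega)\big),\\
	(\kappa_-,y_-,s_-)&:=\big(-\tfrac12,\ -(1-\rho)\tw,\ -\rho(1-\omega)\big).
\end{align*}
They give the same values of
\begin{align}\label{e.Vbeta}
	V:=ys>0,\qquad\beta:=\kappa-y-s+y_x/y.
\end{align}
Both triples solve
\begin{align}\label{e.levi}
	y_t=(y_x-y^2+2\kappa y-2V)_x,\qquad s_t=-(s_x+s^2-2\kappa s+2V)_x.
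\end{align}
For the first triple, this follows by expanding
\begin{align*}
	\partial_ty_+&=-\big(\tw j+\rho\tilde\jmath-\sigma(\rho)\sigma(\tw)\big)_x,\\
	\partial_ts_+&=\big((1-\omega)j+(1-\rho)j^*+\sigma(\rho)\sigma(\omega)\big)_x.
\end{align*}
For the second, use the symmetry $(x,\rho)\mapsto(-x,1-\rho)$ of \eqref{e.system}.

Set $W:=2V$ and $U:=U_W$.
The equations \eqref{e.levi} are the compatibility conditions for a forward solution $f$ and a backward solution $f^*$ with
\begin{align}\label{e.ff}
	f_x/f=\kappa-y,\qquad f^*_x/f^*=s-\kappa.
\end{align}
We take $f>0$ and $f^*$ with the sign of $y$, and we let $\psi^*$ be the $f^*$ of the first triple.
Since $\av{\rho\tw}=\av{\rho\omega}=\br m$, the means of $\kappa_+-s_+$, $\kappa_--s_-$, $\kappa_--y_-$, $\kappa_+-y_+$ are $k_i+k_*$ for $i=1,2,3,4$, in this order.
With $U_i:=U(k_i+k_*)$, Lemma~\ref{l.basic} gives
\begin{align}\label{e.Ui}
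	(U_1,U_2,U_3,U_4)=(\Var s_+,\Var s_-,\Var y_-,\Var y_+).
\end{align}

\medskip
\noindent\textbf{Step 2: a one-parameter family of triples.}
For either triple, set $h:=e^{\kappa x+\kappa^2t}f^*$, $P:=sh/f$, and $Q:=yf/h$.
Given \eqref{e.ff}, the backward equation for $f^*$ is equivalent to the second identity in
\begin{align}\label{e.h}
	h_x=Pf,\qquad h_t=Pf_x-P_xf.
\end{align}
Cross-differentiating shows that $P$ is a backward solution.
Likewise, $\tilde h:=e^{-\kappa x-\kappa^2t}f$ satisfies $\tilde h_x=-Qf^*$ and $\tilde h_t=Qf^*_x-Q_xf^*$, so $Q$ is a forward solution.
We have $PQ=V$ and $Q_x/Q=\beta$.
After normalization, the two triples therefore give the same positive pair $(P,Q)$.

Now take any $k\ne k_Q:=\av{\beta}$, and let $f=\psi_k=e^\phi$.
There is a unique $h$ that satisfies \eqref{e.h} with $h/(Pf)$ periodic.
It is a constant multiple of the integral of $Pf$ over one spatial period starting at $x$, and it has the sign of $k-k_Q$.
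By \eqref{e.h} and $W=2PQ$, the function $f_x+Qh$ is a forward solution.
By Lemma~\ref{l.basic}\ref{l.gs}, it equals $\kappa f$ for a constant $\kappa=\kappa(k)$.

Set $y:=Qh/f$ and $s:=Pf/h$.
Then \eqref{e.Vbeta} and \eqref{e.ff} hold, and $f^*:=e^{-\kappa x-\kappa^2t}h$ is a backward solution.
The two triples of Step~1 are the members $k=k_4+k_*>k_Q$ and $k=k_3+k_*<k_Q$ of this family.
Writing bars for averages, we have
\[
	\bar s=k-k_Q,\qquad\bar y=\kappa-k,\qquad\Var y=U(k),\qquad\Var s=U(k^*),
\]
where $k^*:=\kappa-\bar s=k_Q+\bar y$.
The identity $\av{\partial_t\log|y|}=0$ and \eqref{e.lyap} give
\begin{align}\label{e.sum}
	U(k)+U(k^*)=U(k_Q)-2\bar V+2\bar s\bar y.
\end{align}
Also, \eqref{e.Vbeta} reads $y_x=V+(\beta-\kappa)y+y^2$, whence
\begin{align}\label{e.phi}
	\phi_x=\kappa-y,\qquad\phi_t=\kappa^2-(\kappa+\beta)y+V,\qquad B:=\av{\beta y}=k\bar y-\bar V-U(k).
\end{align}

\medskip
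\noindent\textbf{Step 3: integrating along the family.}
Let a prime denote $\partial_k$, and note that $\kappa'=1+\bar y'$.
Apply \eqref{e.null} to $\phi$ and $\phi'$, and use \eqref{e.phi}.
The result is
\[
	\Cov(V,y)'=\bar yB'-B\bar y'-\kappa'U(k)=\bar y^2-\bar yU'(k)+\bar V\bar y'-U(k).
\]
Combining this with the derivative of \eqref{e.sum} shows that
\[
	\Psi(k):=\bar y\,\big(\bar V+U(k^*)-\bar s\bar y\big)-\Cov(V,y)
	\qquad\text{satisfies}\qquad
	\Psi'=U(k)+U(k^*)(k^*)'.
\]

We claim that $\sup|y|=O(1/|k|)$ as $k\to\pm\infty$.
For large positive $k$, we have $\kappa>k$, and $y_x<0$ whenever $y\in[C/k,1]$, for a suitable $C$.
A periodic $y$ must avoid this interval.
It cannot stay above $1$, since that would give $k-k_Q=\bar s\le\max V$.
The case $k\to-\infty$ is symmetric.
Hence $\Psi\to0$ and $k^*\to k_Q$ at both ends.
Integrating $\Psi'$ from $+\infty$ to $k_4+k_*$ and from $-\infty$ to $k_3+k_*$ gives
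\begin{align}\label{e.FPsi}
	\calF_m(U(\cdot+k_*))=\Psi(k_4+k_*)-\Psi(k_3+k_*).
\end{align}

\medskip
\noindent\textbf{Step 4: evaluating \eqref{e.FPsi}.}
Write $\sigma_0:=\sigma(\br)$.
We have $\bar y_+=\br m$, $\bar y_-=-(1-\br)m$, $\bar s_\pm\bar y_\pm=\sigma_0\sigma(m)$, and $y_+-y_-=\tw$.
So the right side of \eqref{e.FPsi} is
\begin{align}\label{e.eval}
	m\big(\bar V+\br U_1+(1-\br)U_2-\sigma_0\sigma(m)\big)-\Cov(V,\tw).
\end{align}
Apply \eqref{e.null} to the functions $\phi$ of the two triples.
By \eqref{e.phi},
\begin{align*}
	\Cov(V,\tw)&=-\Cov(y_+,y_-)+B_+\bar y_--B_-\bar y_+\\
	&=\av{\sigma(\rho)\tw^2}-(2-m)m^2\sigma_0+m\big(\bar V+\br U_3+(1-\br)U_4\big).
\end{align*}

The continuity equation gives $\av{j\rho_xF(\rho)}=0$ for every smooth $F$.
Since $\sigma(\rho)(\tw^2-\omega^2)=\rho_x(1-j/\sigma(\rho))$, we get $\av{\sigma(\rho)\tw^2}=\av{\ell}$.
Next, the functions $\kappa_--y_-$ and $\kappa_+-s_+$ have difference $\rho_x/\rho-\rho$ and sum $-j/\rho$.
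These have means $-\br$ and $(1-\br)(2m-1)$.
By \eqref{e.Ui}, $U_3-U_1=\av{j}-\sigma_0(1-2m)$, and by symmetry $U_4-U_2$ has the same value.
Inserting these identities into \eqref{e.eval} gives
\[
	-m\av{j}-\av{\ell}+\sigma_0\sigma(m)=\calA_\lambda-\mu_0(\lambda).\qedhere
\]
\end{proof}

\subsection{The traveling wave}

\begin{prop}\label{p.wave}
If $(\tau,\xi)$ is a critical point of $\calF_m(U_{\tau,\xi})$, then some traveling wave has $\calA_\lambda=\mu_0(\lambda)+\frac1E\calF_m(U_{\tau,\xi})$.
\end{prop}
\begin{proof}
Let $\alpha_i:=\ai(k_i+\xi)$, which satisfy \eqref{e.abel}, and let $\wp_i:=\wp(\alpha_i)$.
Define
\begin{align}\label{e.wasepwave}
\begin{split}
	\rho(x)&:=\br+\tfrac1E\big(b(x+\alpha_3)-b(x+\alpha_1)\big),
	\qquad c:=\tfrac1E(\wp_1+\wp_4-\wp_2-\wp_3),\\
	\omega(x)&:=m+\tfrac1E\big(b(x)-b(x+\alpha_1-\alpha_2)\big).
\end{split}
\end{align}
We will show that $(\rho,\omega)(x-ct)$ is a critical pair.

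Set $p_i:=p(x;\alpha_i)$ for $i=1,3$, and $p_i:=p(x+\alpha_1-\alpha_2;\alpha_i)$ for $i=2,4$.
By \eqref{e.abel}, $E\rho=p_1-p_3$, $E(1-\rho)=p_4-p_2$, and $E\omega=p_1-p_2$.
Subtracting the equations \eqref{e.lame} in pairs gives
\begin{align}\label{e.ric}
\begin{split}
	\rho_x+\rho(2p_1-E\rho)&=(\wp_1-\wp_3)/E,\\
	-\rho_x+(1-\rho)(2p_2+E(1-\rho))&=(\wp_4-\wp_2)/E.
\end{split}
\end{align}
If $\wp_1\ne\wp_3$, then $\rho_x$ has the same nonzero value at all zeros of $\rho$, so the periodic function $\rho$ has no zeros.
If $\wp_1=\wp_3$, the same conclusion follows from uniqueness for the ODE.
Arguing likewise for $1-\rho$ gives $0<\rho<1$.

Multiply the first equation in \eqref{e.ric} by $1-\rho$ and the second by $\rho$, and subtract.
With $j$ as in \eqref{e.control}, the result is $j=c\rho-(\wp_1-\wp_3)/E$.
This gives the first equation in \eqref{e.system}.
Exchanging the indices $2$ and $3$ and replacing $x$ by $-x-\alpha_1$ exchanges $\rho$ and $\omega$ and preserves $c$.
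This gives the second equation and $0<\omega<1$.
By \eqref{e.auto}, \eqref{e.abel}, and \eqref{e.crit},
\[
	E^2\Cov(\rho,\omega)=R_b(\alpha_2)+R_b(\alpha_3)-R_b(\alpha_1)-R_b(\alpha_4)=\tfrac12\calF_m(U'_{\tau,\xi})=0.
\]

It remains to identify the potential in Proposition~\ref{p.trace}.
The first equation in \eqref{e.ric} and the formula for $j$ give $\psi^*_x/\psi^*=\frac c2-p_1(x-ct)$.
Up to a function of $t$, the backward equation and \eqref{e.lame} then give
\[
	W=(\partial_xp_1-p_1^2)(x-ct)=-2b'(x-ct+\alpha_1).
\]
Hence $U_W=U_\tau(\cdot+\frac c2)$ and $k_*=\xi-\frac c2$, so $U_W(\cdot+k_*)=U_{\tau,\xi}$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.wasep}, and of Theorem~\ref{t.main} for the WASEP}
Maximizing over $j$ gives $\lambda j-\ell\le\lambda(\lambda+E)\sigma(\rho)-\lambda\rho_x$.
For $\lambda\notin(-E,0)$, Jensen's inequality then shows that a constant path attains $\mu(\lambda)=\mu_0(\lambda)$.

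Let $\lambda=-Em$ with $m\in(0,1)$.
We first show that $\calF_m$ attains its maximum over $\calC$.
Since $\ai'_\tau$ is a probability density,
\[
	\calF_m(\ai'_\tau(\cdot+\xi))\le2\int_0^{2E}\ai'_\tau(k+\xi)\,\d k-1.
\]
By Lemma~\ref{l.tau}, there are $\tau_0$ and $\xi_0$, independent of $m$, such that this is negative whenever $\tau<\tau_0$ or $|\xi|>\xi_0$.
By \eqref{e.Uint}, the maximization can be restricted to $\tau\in[\tau_0,\infty]$ and $|\xi|\le\xi_0$, where $\tau=\infty$ stands for the zero function.
This family is compact in $L^1(\R)\cap C_{\mathrm{loc}}(\R)$, so a maximizer exists.

If $R\le\pi$, Proposition~\ref{p.ext}\ref{p.ext.a} shows that zero is the only maximizer over $\calC$, and that it maximizes over $\calU$.
If $R>\pi$, the same result and Lemma~\ref{l.tau} show that the maximum is positive.
A maximizer is then a critical point.
By Proposition~\ref{p.ext}\ref{p.ext.b}, it is unique and maximizes over $\calU$.
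In both cases, Propositions~\ref{p.critical}--\ref{p.trace} give
\[
	\mu(\lambda)\le\mu_0(\lambda)+\tfrac1E\sup_{\calU}\calF_m=\mu_0(\lambda)+\tfrac1E\max_{\calC}\calF_m.
\]
Equality is attained by a constant path or by the wave in Proposition~\ref{p.wave}.

The derivative $\partial_m\calF_m(U)=E(U(k_1)-U(k_3))$ is jointly continuous on the compact family, and the maximizer is unique.
By Danskin's theorem, $\mu$ is $C^1$ on $(-E,0)$.
It equals $\mu_0$ near $-E$ and $0$, so it is $C^1$ on $\R$, and $\mu'$ takes every real value.

Given $q$, choose $\lambda$ with $\mu'(\lambda)=q$.
The mean current of a path that attains $\mu(\lambda)$ is a subgradient of $\mu$ at $\lambda$, and hence equals $q$.
Lemma~\ref{l.reduce} now gives $\Phi(q)=\Phi_{\mathrm{tw}}(q)=\lambda q-\mu(\lambda)$, which is the Legendre transform of $\mu$.

Finally, write $q=E\sigma(\br)(1-2m_0)$, so that $\Phi_0'(q)=-Em_0$.
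Since $\Phi$ is convex and $\Phi\le\Phi_0$, we have $\Phi(q)=\Phi_0(q)$ if and only if $\mu(-Em_0)=\mu_0(-Em_0)$.
The latter fails exactly when $E^2\sigma(\br)\,m_0(1-m_0)>\pi^2$, which is \eqref{e.threshold}.
\qed

\end{document}
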